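# Stability of relaxation shocks and Riemann solutions of arbitrary amplitude in thermal nonequilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish nonlinear asymptotic stability of large wave patterns for a polytropic gas with a relaxing internal mode, with no spectral hypothesis. This system violates the Shizuta–Kawashima condition, and its strong shock profiles contain a subshock. We show that all smooth profiles are stable, whatever the heat capacity of the internal mode. For a class of gases that includes the diatomic ones, we show that all discontinuous profiles are stable as well, from the birth of the subshock to arbitrarily large Mach number.

For these gases, every vacuum-free Riemann solution of the equilibrium Euler equations is realized by an asymptotically stable pattern of shocks, rarefactions and a contact wave, of any strengths. The only exception is a shock at exactly the Mach number where the subshock appears. Perturbations are small in $H^2$, with no localization or zero-mass condition. The proof rests on an explicit energy identity for the fluxes of the conserved quantities, matched outside the shock layers to the available energy of the gas.

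## Section 1. Introduction

When a gas is compressed quickly, the energy stored in molecular vibration lags behind the translational temperature. In Lagrangian coordinates, the classical model of this effect [BT, Li, VK] is
$$
v_t-u_X=0,\quad u_t+p_X=0,\quad \big(aT+b\theta+\tfrac12u^2\big)_t+(pu)_X=0,\quad \theta_t=\tau^{-1}(T-\theta). \tag{1.1}
$$
Here $v$ is the specific volume, $u$ the velocity, $T$ the temperature, $p=T/v$ the pressure, and $\theta$ the temperature of the internal mode. The heat capacities $a,b$ and the relaxation time $\tau$ are positive constants. Vibration in a diatomic gas corresponds to $a=5/2$, $0<b\le1$. We take $\tau=1$ and write
$$c=a+b,\qquad K=a+1,\qquad \alpha=a/K .$$
The equilibrium system, obtained by setting $\theta=T$, is the Euler system with exponent $\gamma_e=1+1/c$. The characteristic speeds of (1.1) are those of the Euler system with the frozen exponent $\gamma_f=1+1/a$.

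System (1.1) heads the list of examples in the work of Mascia and Zumbrun [MZ.1] on the stability of relaxation shocks. It nevertheless lies outside their theory, in three ways that they single out as problems.

- Their strict dissipativity condition fails, because entropy waves are not damped.
- Strong profiles contain a subshock.
- At large amplitude, their spectral stability condition is a hypothesis that still has to be verified.

For strictly dissipative systems much is known, starting from Liu [L]. Weak profiles are spectrally stable [PZ, MZ.3], and spectral stability of a smooth profile implies nonlinear stability [MZ.2]. Profiles with subshocks were treated for the Saint-Venant equations in [YZ, SYZ]. The general damping estimates of [B] still require every mode to be damped at the endstates.

For (1.1), Zeng [Ze] proved stability of constant states, and Xie [X] computed the profile. We also recall work of T. Luo and H. Wang on rarefaction waves alone.

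The closest results concern the Navier–Stokes equations. Kang, Vasseur and Wang [KVW] proved stability of generic Riemann solutions of small amplitude. Without heat conduction the entropy mode is again undamped. In that case Guo, Li, Wu and Xu [GLWX] recently treated a weak shock together with a weak rarefaction, and left patterns containing a contact wave open. Humpherys [Hu] proved spectral stability of sufficiently strong heat-conducting layers. We know of no published stability theorem for shocks of (1.1), of any strength.

In the present paper we treat shocks and complete Riemann solutions of (1.1) at arbitrary amplitude.

**1.1. Structure of profiles.** Consider a Lax 1-shock of the equilibrium system with mass flux $m$, and put $x=t+X/m$, so that gas crosses the wave toward increasing $x$. The case of a 3-shock follows by reflection.

Multiply $v,u,p$ by $m/k,\ 1/k,\ 1/(mk)$ and $T,\theta$ by $k^{-2}$, for a suitable $k>0$, and add a constant to $u$. The conservation laws for a traveling wave then become
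$$u=v,\qquad p=1-v,\qquad KT+b\theta=h:=h_0-\tfrac12v^2. \tag{1.2}$$
Set
$$v_e=\frac{c+1}{2c+1},\qquad v_f=\frac{K}{2a+1},\qquad \Delta_0=2(v_f-v_e)=\frac{2b}{(2a+1)(2c+1)}.$$
The endstates satisfy $v_e<v_-<1$ and $v_+=2v_e-v_-$, and $h_0=(c+1)v_--(c+\frac12)v_-^2\ge\frac12$. The equation $\theta'=T-\theta$ gives
$$\varpi:=-v'=\frac{(2c+1)(v_--v)(v-v_+)}{2(2a+1)(v_f-v)},\qquad b\theta'=(2a+1)(v_f-v)\varpi. \tag{1.3}$$
The square of the local frozen Mach number is $A=\alpha v/p$, and
$$1-A=\frac{(2a+1)(v_f-v)}{Kp}.$$
Let $M_f$ be the frozen Mach number of the upstream state. Equation (1.3) and the jump conditions give the following classical description.

**Lemma 1.1.** *If $M_f<1$, that is $v_-<v_f$, the profile is smooth and $v$ decreases from $v_-$ to $v_+$. This shock is called fully dispersed.*

*If $M_f>1$, the profile is constant for $x<0$. It jumps at $x=0$, with $\theta$ continuous, to $v_*=2v_f-v_-=v_++\Delta_0$, and then decreases to $v_+$. This shock is called partly dispersed.*

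*In both cases $\varpi$ decays exponentially. The quantity $T-\theta\ge0$ and all derivatives of the profile are $O(\varpi)$.*

We consider shocks satisfying one of the following.

(H1) $M_f<1$, $a\ge3/2$, and $b>0$ is arbitrary.

(H2) $M_f>1$, $a\ge5/2$, and $0<b\le2a/5$.

For a diatomic gas, these cover every shock with $M_f\ne1$.

**1.2. Stability of shocks.** We describe states by $W=(P,u,R,s)$, where
$$P=\log p,\qquad N=\log(T/\theta),\qquad R=P-KN,\qquad s=a\log T+\log v+b\log\theta .$$
Thus $s$ is the entropy, and $N$ measures the departure from equilibrium. The perturbation of a background $\bar W$ is written
$$w=W-\bar W=(y,S),\qquad y=(\tilde P,\tilde u,\tilde R).$$
Norms are taken piecewise when there are subshocks.

An initial perturbation is *admissible* if it is piecewise $H^\infty$ and satisfies the compatibility conditions of all orders at the subshocks. For example, it may vanish near them.

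**Theorem 1.2.** *Let a shock satisfy (H1) or (H2). For every admissible $w_0$ with $\|w_0\|_{H^2}$ sufficiently small, (1.1) has a global solution, smooth except for the subshock in case (H2). There is a shift $\delta(t)$ such that the perturbation $w$ of the profile $\bar W(x-\delta(t))$ satisfies*
$$\sup_{t\ge0}\|w(t)\|_{H^2}\le C\|w_0\|_{H^2}.$$
*Moreover, there is a function $S_\infty(X)\in H^2(\mathbb R)$ such that*
$$\|y(t)\|_{L^\infty}+\|S(t)-S_\infty\|_{L^\infty}+|\delta'(t)|\to0\quad\text{as }t\to\infty. \tag{1.4}$$

The limit $S_\infty$ cannot be expected to vanish. Indeed, any equilibrium state with constant $p,u$ and arbitrary $s(X)$ is a stationary solution of (1.1).

**1.3. Stability of Riemann solutions.** Fix a vacuum-free Riemann solution of the equilibrium system. It consists of a 1-wave, a contact at $X=0$ between states $W_l$ and $W_r$, and a 3-wave. For a large parameter $d$, define $W_1$ as follows, and define $W_3$ by reflection.

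- If the 1-wave is a shock, $W_1$ is its profile, evaluated at $x_1=t-\delta_1(t)+(X+d^2)/m_1$.
- If it is a rarefaction, let $\lambda^e$ solve $\lambda^e_t+\lambda^e\lambda^e_X=0$. The initial datum is the affine function of $\tanh((X+d^2)/d)$ that joins the extreme speeds of the fan. Let $(P,u,s)$ be the point of the rarefaction curve with speed $\lambda^e$, and put $N=P_t/(c+1)$.
- If the wave is absent, $W_1=W_l$.

Fix any smooth function $\varkappa$ equal to $0$ for $X\le-1$ and to $1$ for $X\ge1$, and set
$$\bar W=(1-\varkappa(X))W_1+\varkappa(X)W_3. \tag{1.5}$$
On the strip $|X|\le1$, this is exponentially close to the stationary contact wave $(1-\varkappa)W_l+\varkappa W_r$.

Our main result is the following.

**Theorem 1.3.** *Suppose that each shock in the Riemann solution satisfies (H1) or (H2). No other restriction is placed on the wave strengths. Then there are constants $d_0,\varepsilon_0,C>0$ with the following property.*

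*Let $d\ge d_0$, and let $w_0$ be an admissible perturbation of (1.5), taken at $t=0$ with zero shifts, with $\|w_0\|_{H^2}\le\varepsilon_0$. Then (1.1) has a global solution whose only discontinuities are the subshocks. There are shifts $\delta_j(t)$ such that*
$$\sup_{t\ge0}\|w(t)\|_{H^2}\le C\big(\|w_0\|_{H^2}+d^{-1/4}\big),$$
*and (1.4) holds, with $\delta$ denoting the collection of shifts.*

**Corollary 1.4.** *For any such solution, the functions $W(X/\tau,t/\tau)$ solve (1.1) with relaxation time $\tau$. As $\tau\to0$ they converge to the Riemann solution, locally uniformly in $t>0$ away from its discontinuities.*

**Remark 1.5.** We do not treat the threshold $M_f=1$, where the profile has a corner at a sonic point. We also do not treat partly dispersed shocks outside (H2), or variable $a,b,\tau$. The constants in (H2) come from our choice of multiplier, and we do not claim that they are sharp. No decay rates are asserted, since the data are not localized.

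**1.4. Discussion of the method.** The classical energy method for shocks [Go, KM] uses antiderivatives of the perturbation, and so requires zero mass. The *fluxes* of the conserved quantities satisfy the same linear system as these antiderivatives. They exist for all data and are insensitive to the shift. Flux variables are familiar from Evans function computations [BHLZ]. Our main task is to find a multiplier for this system that is coercive at every amplitude.

The resulting quadratic form does not control the cubic terms far from the shock. There we replace it by the available energy of the gas, which obeys an exact nonlinear identity even across a strong contact. The two forms can be matched because the first gives more weight to outgoing sound waves than to incoming ones. This plays the role of the weight in the relative entropy theory of extremal shocks [LV, KVW].

The higher-order estimates adapt known devices. These are Goodman weights, Kawashima's compensating terms [Kaw], the corrected diagonalization of [MZ.2, B], and integration of the entropy along particle paths as in [GLWX].

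**Plan of the paper.** Section 2 sets up the perturbation equations. In Section 3 we derive the energy identity in a shock layer, and in Section 4 we prove its coercivity. Section 5 bounds the solution in terms of its size near the shocks. Section 6 combines these estimates and proves the theorems. Appendix A1 contains the bounds on the background.

## Section 2. The Perturbation Equations

In the variables $W$ we have $(c+1)\log v=s+bN-cP$, and (1.1) reads
$$
\begin{aligned}
P_t+\frac{u_X}{\alpha v}&=-\frac ba(1-e^{-N}), & u_t+pP_X&=0,\\
R_t&=b(1-e^{-N})+K(e^N-1), & s_t&=b_0(N):=2b(\cosh N-1).
\end{aligned}\tag{2.1}
$$
Write the first three equations as $(P,u,R)_t+\mathbf M(W)(P,u,R)_X=\mathbf b(N)$.

We use the standard local theory of shock fronts [LY, M, Me]. Admissible data generate a unique solution of the same piecewise regularity. It can be continued as long as its Lipschitz norm is bounded, its values stay in a compact set of states, and its subshocks remain uniformly stable Lax shocks. The stability condition for the subshocks is checked in Section 5.

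**2.1. Shifts.** For a partly dispersed shock, $\delta_j$ is chosen so that the subshock lies at $x_j=0$. For a fully dispersed shock, it is determined by
$$\int\varphi(x_j)\,\tilde\theta\,dx_j=0, \tag{2.2}$$
where $0\le\varphi\in C_c^\infty(-1,1)$ is fixed and nonzero. Tildes always denote perturbations.

Since $\bar\theta'>0$, the implicit function theorem applies and gives $\delta_j(0)=O(\|w_0\|_{H^2})$. Differentiating (2.2) gives $|\delta_j'|^2\lesssim\int_{|x_j|\le1}|w|^2$. For both types of shock, $|\delta_j'|\lesssim\sup_{|x_j|\le1}|w|$. Implicit constants never depend on $d$ or on time.

**2.2. Equations.** Call $\{X<-1\}$ and $\{X>1\}$ the two *sides*. Let $\varpi=\varpi(x_j)$ on a side that carries a shock, and $\mathfrak r=\bar u_X\ge0$ on a side that carries a rarefaction. Both are set to zero elsewhere.

Write $|w|_k=\sum_{i\le k}|\partial_X^iw|$, and note that $\tilde N=(\tilde P-\tilde R)/K$. Then
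$$y_t+\mathbf M(W)y_X=\mathbf b(\tilde N)+\mathcal G,\qquad S_t=b_0(\tilde N)+\mathcal G_4, \tag{2.3}$$
where
$$\mathcal G=-\big(\mathbf M(W)-\mathbf M(\bar W)\big)(\bar P,\bar u,\bar R)_X+O(\bar N\tilde N)+O(\varpi\delta')+(f_1,f_2,f_3).$$
For $k\le2$,
$$|\mathcal G|_k\lesssim(\varpi+\mathfrak r)|w|_k+\varpi|\delta'|+|f|_k,\qquad |\mathcal G_4|_k\lesssim(\varpi+\mathfrak r)|\tilde N|_k+\varpi|\delta'|+|f_4|_k .$$
The term $f=(f_1,\dots,f_4)$ contains the residual of the rarefactions and all the exponentially small terms on the strip. It vanishes on a side without a rarefaction. By Appendix A1,
$$\|\mathfrak r\|_{L^\infty}+\|f\|_{L^1\cap H^2}\lesssim(d+t)^{-1},\qquad \|f_4\|_{H^2}\lesssim(d+t)^{-3/2},\qquad \sup_X\int_0^\infty\mathfrak r\,dt\lesssim1. \tag{2.4}$$

**2.3. The norm.** Consider a solution on $[0,t_0]$. Define
$$\Sigma_k(X)=\sup_{t\le t_0}|S|_k(X,t),\qquad \mathcal L_L=\sum_j\Big(|\delta_j'|^2+\int_{|x_j|\le L}|w|^2\,dx_j\Big).$$
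Let $\mathcal T$ be the sum of the traces of $|w|_2^2$ on both sides of the subshocks. Put
$$\mathcal N^2=\sup_{t\le t_0}\|y\|_{H^2}^2+\|\Sigma_2\|_{L^2}^2+\int_0^{t_0}\big(\|\tilde N\|_{L^2}^2+\|y_X\|_{H^1}^2+\mathcal T+\mathcal L_1\big)dt,$$
$$\mathcal R=\|w_0\|_{H^2}^2+\mathcal N^3+d^{-1/4}\mathcal N+d^{-1/2}.$$
We assume that $\mathcal N$ is small. Pointwise, $|w|_1+|\delta'|\lesssim\mathcal N$. Our goal is the estimate $\mathcal N^2\lesssim\mathcal R$.

For every bounded weight $\phi\ge0$, on the side of shock $j$,
$$\iint\phi(x_j)|w|_2^2\lesssim\Big(\sup\phi+\int(1+|x|)\phi\,dx\Big)\mathcal N^2. \tag{2.5}$$
For $y$, this follows from $|y|^2\lesssim\mathcal L_1+(1+|x_j|)\|y_X\|_{L^2}^2$. For $S$, it follows from $|S|_2\le\Sigma_2(X)$ and $\partial_tx_j\ge\frac12$.

Call a quantity *negligible* if, for every $\eta>0$, it is at most $\eta\mathcal N^2+C_\eta\mathcal R$ once $d$ is large and $\mathcal N$ is small. Call it *controlled* if the same holds with $\mathcal R$ replaced by $\mathcal R+\int\mathcal L_{L}\,dt$, for some $L=L(\eta)$.

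Both classes are closed under sums. By Young's inequality, they are also closed under weighted geometric means with $\mathcal N^2$. By (2.5), $\iint\varpi|w|^2$ is controlled.

We shall prove that $\mathcal N^2$ is controlled, and that $\int\mathcal L_L\,dt$ is negligible for every $L$. The symbol $\epsilon_*$ denotes a fixed positive constant that may change from line to line.

## Section 3. The Shock Layer in Flux Variables

Fix one shock, normalized as in Section 1.1. We work on its side, in the coordinates $(x,t)=(x_j,t)$, and only in $x>0$ if there is a subshock.

Let a dot denote $\partial_t-\delta'\partial_x$, and let $\mathbf D=\partial_t+\partial_x$. With $\mathfrak e=aT+b\theta+\frac12u^2$, the equations are
$$\dot v+(v-u)_x=0,\quad \dot u+(u+p)_x=0,\quad \dot{\mathfrak e}+(\mathfrak e+pu)_x=0,\quad \dot\theta+\theta_x=T-\theta. \tag{3.1}$$
The first three fluxes are constant on the profile. Let $-V,-U,-E$ be their perturbations. Then
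$$(V,U,E)_x=(\dot v,\dot u,\dot{\mathfrak e})=O(|w|_1).$$

In the rest of Sections 3 and 4, the plain letters $v,p,T,\theta,h$ denote values on the profile. The symbol $\equiv$ denotes equality up to $O(\mathcal N|w|_2)$.

**3.1. The reduced system.** Put $\kappa_0=(c+1)/K$ and
$$\rho=\frac\theta T,\qquad \Lambda=K+b\rho=\frac hT,\qquad \Lambda_2=K+b\rho^2,\qquad g=\frac vh=\frac1{p\Lambda},$$
$$\mu=\frac{v\Lambda_2}{K\Lambda},\qquad \kappa=\kappa_0-\frac\varpi p\Big(\frac1K-\frac1\Lambda\Big),\qquad B=\frac{b\mu}{(c+1)p}.$$
On the profile,
$$p'=\varpi,\qquad h'=\varpi v,\qquad b\theta'=b(T-\theta)=Kp(1-A)\varpi. \tag{3.2}$$
Define
$$e=E-vU+pV,\qquad \sigma=a\dot T+b\dot\theta+p\dot v,\qquad r=\dot\theta-\theta\sigma/h .$$
Differentiating the fluxes gives
$$\mathbf DV\equiv U_x,\qquad \mathbf DU\equiv-\dot p,\qquad \mathbf De\equiv\varpi(U+V),\qquad \sigma\equiv e_x-\varpi(U+V)\equiv-e_t. \tag{3.3}$$
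Applying the dot to the internal energy equation, the relaxation equation and $T=pv$ gives
$$\mathbf D\sigma\equiv\varpi(\dot v+\dot p),\qquad \mathbf D\dot\theta\equiv\dot T-\dot\theta,\qquad \dot T\equiv p\dot v+v\dot p .$$
It follows that $\dot T\equiv T\sigma/h+(v\dot p-br)/K$, and then
$$\dot v\equiv g\sigma-A\dot p-\frac{br}{Kp},\qquad \mathbf Dr\equiv\mu\dot p-\kappa r. \tag{3.4}$$
In the equation for $r$, the coefficient of $\sigma$ is
$$\frac{T-\theta-\theta\varpi g}{h}-\Big(\frac\theta h\Big)'=0 .$$
The coefficient of $\dot p$ is $v/K-\theta\varpi(1-A)/h$, which equals $\mu$ by (3.2).

A moving subshock emits a disturbance that travels with the gas, and we subtract it explicitly. For a fully dispersed shock, put $Y=0$ and $\omega=\Phi=0$ in what follows. Otherwise, let $Y(t)=e(0+,t)$ for $t\ge0$. Extend $Y$ to a $C^1$ function vanishing for $t\le-1$, with $|Y|+|Y'|\lesssim\|w_0\|_{H^2}$ on $t\le0$.

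Put
$$\kappa_1=\kappa+\varpi/p,\qquad \kappa_2=\kappa_1-g\varpi=\kappa_0+\alpha\varpi/p .$$
Define $\bar\omega(x)$ and $\bar\zeta(x)$ by
$$\bar\omega'=-\kappa_1\bar\omega,\quad \bar\omega(0)=\frac{b\rho}{Kp\Lambda},\qquad\quad \bar\zeta'=\frac{\varpi\bar\omega}h,\quad\bar\zeta(0)=\frac1h ,$$
with the initial values evaluated at $x=0+$. Finally, set
$$\omega=\bar\omega\,Y(t-x),\qquad Z=V-ge-\omega,\qquad \zeta=\frac eh-\bar\zeta\,Y(t-x),$$
$$n=\frac1\mu\Big(r-\frac{Kp}b\omega_t\Big),\qquad \Xi=U+n .$$

**Lemma 3.1.** *Let $\Phi=\varpi\bar\zeta+\kappa_2\bar\omega$ and $q=\varpi\zeta-\varpi g(U+Z)+\Phi\,Y(t-x)$. Then*
$$
\begin{aligned}
\mathbf DZ&\equiv U_x+q, & A\,\mathbf DU&\equiv Z_x-q+\kappa_0Bn,\\
\mathbf D\Xi&\equiv-(\kappa+\mu'/\mu)\,n, & \mathbf D\zeta&\equiv\varpi(U+Z)/h .
\end{aligned}\tag{3.5}
$$

**Proof.** By (3.2) and (3.3), $\mathbf D(e/h)\equiv\varpi(U+Z+\omega)/h$. This gives the equation for $\zeta$. It also gives $q\equiv-\mathbf D(ge+\omega)$, and hence the equation for $Z$.

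Next, $(ge)_x\equiv\mathbf D(ge)+g\sigma$, and $br/(Kp)=\kappa_0Bn+\omega_t$. Inserting these and (3.4) into $Z_x=\dot v-(ge)_x-\omega_x$ gives the equation for $U$.

Finally, $Kp\,\omega_t/b$ is annihilated by $\mathbf D+\kappa$. Thus $\mathbf Dn\equiv\dot p-(\kappa+\mu'/\mu)n$, and we add $\mathbf DU\equiv-\dot p$. ∎

**3.2. Boundary values.** At a subshock, evaluate all coefficients at $x=0+$, and put $\Delta=v_--v_*$ and $\xi=\Delta/(Kp)$. Then
$$1-A=(a+\tfrac12)\xi,\qquad T-\theta=\frac{\Delta}{2a+1}. \tag{3.6}$$

**Lemma 3.2.** *At $x=0+$ we have $\zeta=0$. Up to errors $O\big(|w|_1(0-)+\mathcal N|w|_1(0+)\big)$, we also have*
$$U=V=\Delta\delta',\qquad Y=\Delta V,\qquad Z=(1-\xi)V,\qquad \Xi=\Xi_0V,\qquad \Xi_0:=1-\frac1{(2a+1)\mu}.$$

**Proof.** The jump conditions say that $[(V,U,E)]=-\delta'[(v,u,\mathfrak e)]$, with jumps taken on the solution. On the profile, $[v]=[u]=-\Delta$ and $[\mathfrak e]=-\Delta/(2a+1)$. Hence, up to the stated errors, $U=V=\Delta\delta'$ and
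$$e=\Big(\frac1{2a+1}+1-2v_*\Big)V=\Delta V .$$
Since $g+\bar\omega(0)=1/(Kp)$, we get $Z=(1-\xi)V$.

The internal temperature is continuous across $x=0$ for all $t$. So $[\dot\theta]=-\delta'[\theta_x]$, which gives $\dot\theta=-V/(2a+1)$ by (3.6). Finally,
$$\mu n=\dot\theta-\frac\theta h(\sigma+Y'),$$
and $\sigma+Y'$ is an error term by (3.3). ∎

**3.3. The energy identity.** Let $\ell=\ell_0(v-v_+)$ with a constant $\ell_0\ge0$, and let $G=G(v)\ge0$. Both are chosen in Section 4. Put
$$J=Z-AU,\qquad \Pi=Z-U+\ell J,\qquad A_1=\frac12\frac{dA}{dv}=\frac\alpha{2p^2},\qquad g_1=\frac Gh .$$
Multiply the equations (3.5) for $Z,U,\Xi,\zeta$ by
$$Z-A\ell U,\qquad U-\ell Z,\qquad B\Xi,\qquad G\zeta,$$
respectively, and add. The result is
$$\mathcal E_t+\mathcal F_x+Q=O\big(\mathcal N|w|_2\,(|Z|+|U|+|\Xi|+|\zeta|)\big), \tag{3.7}$$
where
$$
\begin{aligned}
\mathcal E&=\tfrac12(Z^2+AU^2+B\Xi^2+G\zeta^2)-A\ell UZ,\\
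\mathcal F&=\tfrac12(Z^2-2UZ+AU^2+B\Xi^2+G\zeta^2)+\tfrac12\ell\big(J^2+A(1-A)U^2\big),\\
Q&=\varpi\Big[Q_0+\tfrac12G_v\zeta^2-\zeta\big(\Pi+g_1(U+Z)\big)\Big]+Q_1+\kappa_0B\ell Zn-\Phi\,Y(t-x)\,\Pi,\\
Q_0&=A_1U^2+A_1\ell(U^2-2UZ)+\tfrac12\ell_0\big(J^2+A(1-A)U^2\big)+g(U+Z)\Pi,\\
Q_1&=B\big[(\kappa+\mu'/\mu)\Xi n-\kappa_0Un\big]-\tfrac12B'\Xi^2 .
\end{aligned}
$$
We shall have $\ell\le\frac14$. Since $A<1$, this gives $\mathcal E\ge0$.

## Section 4. Coercivity

Throughout this section $v<v_f$, so that $p\ge a/(2a+1)$.

**Lemma 4.1.** *If $a\ge3/2$, then $Q_1\ge B(\Lambda/K-\varpi/p)\,n^2$.*

**Proof.** We have $\mu=(KT^2+b\theta^2)/(Kph)$. By (3.2),
$$(KT^2+b\theta^2)'=2Tv\varpi-2b(T-\theta)^2 .$$
Hence, with $\mu_1=b(1-\rho)^2/\Lambda_2$,
$$\frac{\mu'}\mu=-2\mu_1-\frac\varpi p\Big(1+\frac1\Lambda-\frac2{\Lambda_2}\Big),\qquad \frac{B'}B=\frac{\mu'}\mu-\frac\varpi p .$$
Substituting, and using $\Xi=U+n$, we find
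$$\frac{Q_1}B=(\kappa_0-\mu_1)n^2+\mu_1U^2+\frac\varpi p\Big[\Big(1+\frac1{2\Lambda}-\frac1{\Lambda_2}\Big)\Xi^2-\Big(1+\frac1K-\frac2{\Lambda_2}\Big)\Xi n\Big].$$
Here $\kappa_0-\mu_1=\Lambda^2/(K\Lambda_2)\ge\Lambda/K$. In the bracket, the coefficient of $\Xi^2$ is at least $\frac35$, and that of $-\Xi n$ lies in $[0,\frac75]$. So the bracket is at least $-\frac{49}{60}n^2$. ∎

**4.1. Fully dispersed shocks.**

**Proposition 4.2.** *Assume (H1). Take $\ell_0=0$ and $G=h\big((v/v_+)^2-1\big)$. Then*
$$Q\ge\epsilon_*\big[\varpi(Z^2+U^2+\zeta^2)+n^2\big].$$

**Proof.** We have $\frac12<v_-<v_f\le\frac58$. Therefore $\theta\ge v_-(1-v_-)\ge\frac{15}{64}$, and since $T\le\frac14$, we get $\rho\ge\frac{15}{16}$.

Next, $v_--v_+<\Delta_0$, so (1.3) gives $\varpi\le b/(2a+1)^2$. Thus
$$\frac\varpi p\le\frac b{a(2a+1)}\le\frac{b\rho}K ,$$
and Lemma 4.1 gives $Q_1\ge Bn^2$.

Since $v_+>v_f-\Delta_0$ and $\Delta_0\le b/8$,
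$$4p\le\frac{4a}{2a+1}+\frac b2\le a+\frac{9b}{16}\le\alpha\Lambda .$$
This says that $A_1\ge2g$. The square bracket in $Q$ is therefore at least
$$g(Z^2+U^2)+\tfrac12G_v\zeta^2-\zeta\big((1+g_1)Z-(1-g_1)U\big).$$
This form is positive definite if $gG_v>1+g_1^2$.

Now $v_+>1-v_f$, so $v/v_+\le K/a\le\frac53$ and $0\le g_1\le\frac{16}9$. Also $vg\le1/a\le\frac23$. Hence
$$gG_v-1-g_1^2=2(1+g_1)-vg\,g_1-1-g_1^2\ge1+\tfrac43g_1-g_1^2\ge\tfrac{17}{81}.\qquad∎$$

**4.2. Partly dispersed shocks.**

**Proposition 4.3.** *Assume (H2). Take $\ell_0=6$ and $G=\frac{35}6(v-v_+)$. Then*
$$Q\ge\epsilon_*\big[\varpi(Z^2+U^2+\zeta^2)+n^2\big]-\frac{11}8\frac{\Phi^2}\varpi\,Y(t-x)^2. \tag{4.1}$$
*For the boundary values of Lemma 3.2, taken without their errors,*
$$-\mathcal F\ge\frac{17}{112}(2a+1)\,\xi\,V^2. \tag{4.2}$$
*Finally,*
$$\frac{11}8\Delta^2\int_0^\infty\frac{\Phi^2}\varpi\,dx\le\frac{16}{112}(2a+1)\,\xi. \tag{4.3}$$

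Thus the dissipation at the subshock exceeds the cost of the disturbance that it emits.

**Proof.** *Elementary bounds.* Put $\beta=(2a+1)\Delta_0=2b/(2c+1)$. From (H2),
$$\Delta_0\le\tfrac1{24},\quad \ell\le\tfrac14,\quad \frac\beta K\le\tfrac1{14},\quad \frac b{c+1}\le\tfrac27,\quad \frac b{aK}\le\tfrac4{35},\quad v\le\tfrac7{12},\quad g\le\frac1{Kp}\le\tfrac{24}{35}.$$
We also have $h\ge\frac{35}{72}$. For $v\le\frac16$ this follows from $h\ge(1-v^2)/2$, and otherwise from $h\ge KT$. Hence $g_1\le\frac12$.

Put $\nu=\varpi/(v-v_+)$ and $\nu_0=(2c+1)/(2a+1)$. By (1.3), and since $\frac12\Delta\le v_f-v\le\frac12\Delta+\Delta_0$,
$$\frac{\nu_0}2\le\frac{\Delta+\Delta_0}{\Delta+2\Delta_0}\,\nu_0\le\nu\le\nu_0,\qquad\quad 1\le\frac{\nu_0}{\kappa_0}=\frac{v_f}{v_e}\le\frac{25}{24}. \tag{4.4}$$
In particular $\varpi/p\le2b/(a(2a+1))\le\frac2{15}$, so $Q_1\ge\frac{13}{15}Bn^2$.

We claim that
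$$g(1+A)\le3A,\qquad gA\le\tfrac13A_1,\qquad g\le A_1,\qquad \max\{2A,\tfrac9{20}\}\le A_1\le\tfrac{21}{10}. \tag{4.5}$$

For the first inequality, suppose that $v\le\frac13$. Then $g\le2A/(\alpha(1+v))$ and $2(1+A)\le2+3\alpha v\le3\alpha(1+v)$. If instead $v\ge\frac13$, then $A\ge\frac5{14}$, and we use $g\le\frac{24}{35}$.

The next two inequalities follow from $g\le1/(Kp)$, which gives $gA\le2vA_1/K$ and $g\le2pA_1/a$.

For the last, $A_1=(\alpha+A)^2/(2\alpha)\ge2A$. Moreover, $a/(2a+1)\le p\le2c/(2c+1)$ gives
$$\frac{a+5/7}{2K}\le A_1\le2+\frac1{2aK}.$$

*Proof of (4.1).* In the variables $J$ and $U$,
$$
\begin{aligned}
Q_0={}&\big(3+g(1+\ell)\big)J^2+\big[2gA+\ell(g(1+A)-2A_1)\big]UJ\\
&+\big[A_1(1+\ell(1-2A))+(1-A)(3A-g(1+A))\big]U^2 .
\end{aligned}
$$
By (4.5), the coefficient of $UJ$ has modulus at most $\frac23A_1$. Hence
$$Q_0\ge2J^2+A_1\big(1+\ell(1-2A)-\tfrac19A_1\big)U^2 .$$
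If $A\le\frac12$, the coefficient of $U^2$ here is at least $\frac9{20}\cdot\frac{19}{20}$. If $A\ge\frac12$, it is at least $\frac34-\frac19$.

By (4.4), $\kappa_0\ell^2\le\frac32\nu_0(v-v_+)\le3\varpi$. Also $\kappa_0B\le bA/(aK)\le\frac4{35}A$. Therefore
$$|\kappa_0B\ell Zn|\le\tfrac45Bn^2+\tfrac3{28}\varpi AZ^2\le\tfrac45Bn^2+\tfrac3{14}\varpi(J^2+A^3U^2).$$
In both ranges of $A$, it follows that
$$\varpi Q_0+Q_1+\kappa_0B\ell Zn\ge\varpi\mathcal Q+\tfrac1{15}Bn^2,\qquad \mathcal Q:=\tfrac74J^2+\tfrac25U^2 .$$

Next, we have
$$|\Pi|\le\tfrac54|J|+|U|,\qquad |\Pi+g_1(U+Z)|\le\tfrac74|J|+|U| .$$
The squares of these quantities are at most $\frac{95}{28}\mathcal Q$ and $\frac{17}4\mathcal Q$, respectively. Thus
$$|\zeta(\Pi+g_1(U+Z))|\le\tfrac{17}6\zeta^2+\tfrac38\mathcal Q,\qquad |\Phi Y\Pi|\le\tfrac{11}8\frac{\Phi^2Y^2}\varpi+\tfrac{95}{154}\varpi\mathcal Q .$$
Since $\frac{17}6<\frac{35}{12}=\frac12G_v$ and $\frac38+\frac{95}{154}<1$, we obtain (4.1).

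*Proof of (4.2).* All coefficients are now evaluated at $x=0+$. By (3.6), $J=(a-\frac12)\xi V$, and
$$-\frac{2\mathcal F}{\xi V^2}=(1-\ell)(a+\tfrac12)+(2a\ell-1)\xi-\frac{B\Xi_0^2}\xi .$$
The sum of the first two terms is affine in $\ell$. Since $\xi\le1/K$, it is at least $\frac38(2a+1)$ at both $\ell=0$ and $\ell=\frac14$.

For the third term, we have
$$B\Xi_0^2=\frac{b}{c+1}\,\frac{(v_f-K\mu)^2}{Kp\cdot K\mu},\qquad v_f-K\mu=\frac\Delta2+\frac{b\rho\,v(1-\rho)}\Lambda .$$
By (3.6), $v(1-\rho)=\Delta/((2a+1)p)$, which lies between $\Delta/(2a)$ and $\Delta/a$. Also $v/(K\mu)\le\Lambda/K\le1+\frac25\rho$. Hence
$$\frac{B\Xi_0^2}\xi\le\frac27\cdot\frac a2\,(1-\rho)\Big(1+\frac{8\rho}{35}\Big)^2\Big(1+\frac{2\rho}5\Big)\le\frac a7(1-\rho)e^{6\rho/7}\le\frac{2a+1}{14}.$$
Since $\frac38-\frac1{14}=\frac{17}{56}$, this proves (4.2).

*Proof of (4.3).* Let $\|\cdot\|$ be the norm of $L^2(dx/\varpi)$ on $x>0$. Put $\hat\xi=K\xi=\Delta/p(0+)\in(0,1]$.

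We have $\bar\omega\le\bar\omega(0)<\frac15$ and $h\ge h(0+)$. Hence $\bar\zeta\le1.01/h(0+)$, and
$$\|\varpi\bar\zeta\|\le1.01\,\Delta_0^{1/2}/h(0+).$$

Since $\kappa_1\ge\kappa_2\ge\kappa_0$, (4.4) gives
$$-\Big(\frac{\bar\omega^2}{v-v_+}\Big)'=(2\kappa_1-\nu)\frac{\bar\omega^2}{v-v_+}\ge\frac{23}{24}\,\frac{\kappa_2\bar\omega^2}{v-v_+}.$$
Using $\Delta/\Delta_0\ge10\hat\xi$ and $\alpha/p\le2$, it also gives
$$\frac{\kappa_2}\nu\le1+\frac{\Delta_0}{\Delta+\Delta_0}+2\Delta_0\le\frac{13}{12}+\frac1{1+10\hat\xi}.$$
Together these yield $\|\kappa_2\bar\omega\|\le k_*\,\bar\omega(0)\Delta_0^{-1/2}$. We may take $k_*=\frac32$ for $\hat\xi\le\frac14$, and $k_*=\frac65$ for $\hat\xi\ge\frac14$.

At $x=0+$, put $\hat\rho=(c+1)\rho/\Lambda$. Then $1-\hat\rho=K(1-\rho)/\Lambda$. Moreover $0\le1-\hat\rho\le\hat\xi$, by (3.6) and $v_*\ge1/(2a+1)$. We have
$$\frac{\Delta\Delta_0}h=\beta\xi\,\frac{1-\hat\rho}{\hat\xi},\qquad \Delta\bar\omega(0)\le\beta\xi\hat\rho .$$
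The resulting bound for $\Delta\|\Phi\|$ is affine in $\hat\rho\in[1-\hat\xi,1]$. Evaluating at the endpoints,
$$\Delta\|\Phi\|\le\beta\xi\Delta_0^{-1/2}k^*,\qquad k^*=\max\{k_*,\ 1.01+k_*(1-\hat\xi)\}.$$

If $\hat\xi\le\frac14$, then $\hat\xi(2.51-1.5\hat\xi)^2<1.14$. If $\hat\xi\ge\frac14$, then $\hat\xi(2.21-1.2\hat\xi)^2<1.34$ and $\hat\xi k_*^2\le1.44$. Thus $\hat\xi(k^*)^2\le1.44$ in all cases, and
$$\Delta^2\|\Phi\|^2\le(2a+1)\,\xi\,\frac\beta K\,\hat\xi(k^*)^2\le\frac{1.44}{14}(2a+1)\xi .$$
Since $\frac{11}8\cdot1.44<2$, this proves (4.3). ∎

## Section 5. Damping Estimates

We return to the coordinates $(X,t)$, and plain letters again refer to the solution. The subshocks divide the line into at most two *upstream regions*, where $\bar W$ is constant, and one *main region*.

**5.1. The entropy.**

**Lemma 5.1.** *For $k\le2$,*
$$\|\Sigma_k\|_{L^2}^2\lesssim\mathcal R+\iint\varpi\big(|\tilde N|_k^2+|\delta'|^2\big)+\sum_{\rm subshocks}\int|w|_k^2(0+)\,dt .$$
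*On a side without a shock, the bound is $\mathcal R$ alone. The same is true if the supremum defining $\Sigma_k$ is restricted to an upstream region. In particular, $\int|S|_2^2(0-)\,dt\lesssim\mathcal R$.*

**Proof.** Integrate the derivatives of the equation for $S$ in $t$, at fixed $X$. Each particle crosses a subshock at most once, and $|dX/dt|$ is comparable to $1$ along the subshock. This produces the trace term.

Since $\int\varpi\,dt\lesssim1$ for each $X$, the Cauchy–Schwarz inequality bounds the sources that contain $\varpi$. By (2.4), the remaining sources have $L^1_tH^2_X$ norm $O(\mathcal N^2+d^{-1/2}\mathcal N+d^{-1/2})$. ∎

**5.2. The available energy.** Define
$$\mathcal A=\tfrac12\tilde u^2+T_0\Psi,\qquad T_0=e^{(s+\bar P)/(c+1)},$$
$$\Psi=e^{(\tilde P+b\tilde N)/(c+1)}\big(a+be^{-\tilde N}+e^{-\tilde P}\big)-(c+1).$$
The function $\Psi$ has a nondegenerate minimum $0$ at the origin, so $\mathcal A$ is comparable to $|y|^2$.

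Suppose first that $\bar p,\bar u$ are constant and $\bar N=0$. Then
$$T_0\Psi=aT+b\theta+\bar pv-(c+1)T_0,$$
and (1.1) gives the exact identity
$$\mathcal A_t+(\tilde p\tilde u)_X=-T_0\,b_0(N), \tag{5.1}$$
whatever the entropy profile.

**Lemma 5.2.** *There is $\mathcal Z\ge0$, with $\iint\mathcal Z\lesssim\mathcal R$, such that*
$$\mathcal A_t+(\tilde p\tilde u)_X+\epsilon_*\tilde N^2\le C\varpi\big(|w|^2+|\delta'|^2+|y||y_X|\big)+\mathcal Z .$$

**Proof.** Put $v^\flat=ve^{-b\bar N/(c+1)}$. At fixed $\tilde R$, direct differentiation gives $\partial_{\tilde P}(T_0\Psi)=\alpha v^\flat\tilde p$. Also $\tilde u_t+\tilde p_X=O(\varpi\delta')+f_2$.

The terms $\mathbf b(\tilde N)$ and $b_0(\tilde N)$ in (2.3) contribute $-T_0b_0(\tilde N)$, exactly as in (5.1). Hence
$$
\begin{aligned}
\mathcal A_t+(\tilde p\tilde u)_X+T_0b_0(\tilde N)={}&-\bar u_Xv^\flat\tilde p\Big(\frac1v-\frac1{\bar v}\Big)+\frac{T_0\Psi}{c+1}(\bar P_t+\bar s_t)\\
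&+O\Big(|y|\big(|\bar N|(|\tilde N|+|y_X|)+\varpi|\delta'|+|f|\big)\Big).
\end{aligned}
$$
On a side with a shock, the right side has the stated bound.

On a side with a rarefaction, $\bar P_t\le0$, $\bar s_t=0$ and $|\bar N|\lesssim\mathfrak r$. The first term on the right is a negative multiple, of size $\mathfrak r$, of $\tilde P(c\tilde P-S-b\tilde N)$. It is therefore at most $C\mathfrak r(S^2+\tilde N^2)$. By (2.4) and Lemma 5.1,
$$\iint\mathfrak rS^2\lesssim\mathcal R,\qquad \iint\mathfrak r|y|\big(|\tilde N|+|y_X|\big)\lesssim d^{-1/2}\mathcal N^2 .$$
On such a side $\|y\|_{L^\infty}^2\lesssim\|y\|_{L^2}\|y_X\|_{L^2}$. Hence, by Hölder's inequality,
$$\iint|y||f|\lesssim\mathcal N\Big(\int(d+t)^{-4/3}dt\Big)^{3/4}\lesssim d^{-1/4}\mathcal N .$$

On the strip, the right side is $O(\mathcal N(d+t)^{-2})$ by Appendix A1. ∎

**5.3. Higher derivatives.**

**Proposition 5.3.** *The quantity $\mathcal N^2$ is controlled. In an upstream region, $\int\big(\|y_X\|_{L^2}^2+|w|_2^2(0-)\big)dt$ is negligible.*

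**Proof.** We run the following steps first in the upstream regions. No terms containing $\varpi$ occur there, so the bounds obtained are negligible. We then run them in the main region, where the upstream traces are already known to be negligible.

*Step 1: zeroth order.* Integrate Lemma 5.2. Upstream of a subshock, in normalized units, the outgoing flux is $(1-\delta')\mathcal A+\tilde p\tilde u$. Its quadratic part is
$$\tfrac12(\tilde u^2+A\tilde p^2)+\tilde p\tilde u+\epsilon_*\tilde R^2,$$
which is positive definite because $A>1$ there. Downstream, the jump conditions give $|w(0+)|\lesssim|\delta'|+|w(0-)|$.

Hence $\sup\|y\|_{L^2}^2$, $\iint\tilde N^2$ and $\int|w(0\pm)|^2dt$ are controlled. By interpolation with $\mathcal N^2$, using (2.5), so are
$$\sup\|y_X\|_{L^2}^2,\qquad\iint\tilde N_X^2,\qquad\iint\varpi|w|_1^2,\qquad\int|w|_1^2(0+)\,dt .$$
Consequently $\iint|\mathcal G|_1^2$ is controlled. By Lemma 5.1, so is $\|\Sigma_1\|_{L^2}^2$.

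*Step 2: first order.* For any two functions $\phi_1,\phi_2$,
$$\frac d{dt}\int\phi_{1,X}\,\phi_2\,dX=\int\big(\phi_{1,X}\phi_{2,t}-\phi_{2,X}\phi_{1,t}\big)\,dX+\text{boundary terms}.$$
Take $(\phi_1,\phi_2)=(\tilde u,\tilde N)$, and use
$$\tilde N_t=-\frac{\tilde u_X}{av}+O(|\tilde N|+|\mathcal G|).$$
The boundary terms are $O(|w|\,(|w|_1+|\delta'|))$. Apart from the term in $\tilde u_X^2$, every term is a product of a controlled factor and a factor bounded by $\mathcal N$. So $\iint\tilde u_X^2$ is controlled.

Taking $(\phi_1,\phi_2)=(\tilde P,\tilde u)$ then controls $\iint\tilde P_X^2$, and hence $\iint|y_X|^2$. The trace inequality and Lemma 5.1 now handle $\int|w|_1^2(0-)\,dt$.

*Step 3: diagonalization at second order.* The characteristic speeds are $\lambda_{1,2}=\mp\lambda$, with $\lambda=(p/(\alpha v))^{1/2}$, and $\lambda_3=\lambda_4=0$. The left eigenvectors are given by
$$l_{1,2}w=\tilde u\mp(p/\lambda)\tilde P,\qquad l_3w=\tilde R,\qquad l_4w=S .$$
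Put $z_i=l_iw_{XX}$. Differentiating (2.3) twice gives
$$(\partial_t+\lambda_i\partial_X)z_i=\sum_k\beta_{ik}z_k+\mathcal O_i .$$

The coefficients $\beta_{ik}$ depend only on the background, and they are bounded together with their first derivatives. Those with an index $4$, and their derivatives, are $O(\varpi)$. Furthermore,
$$\beta_{11},\beta_{22}=-\frac b{2aK}+O\big(\varpi+1_{|X|\le1}\big),\qquad \beta_{33}=-\kappa_0+O(\varpi).$$
The remainders satisfy, for $i\le3$,
$$
\begin{aligned}
|\mathcal O_i|&\lesssim|\tilde N|+|y_X|+\varpi(|w|_1+|\delta'|)+\mathcal N(|y_{XX}|+\varpi|S_{XX}|)+|y_X||S_{XX}|+\mathfrak r|w|_2+|f|_2,\\
|\mathcal O_4|&\lesssim\varpi\big(|w|_1+|\delta'|+\mathcal N|w|_2\big)+(|\tilde N|_1+\mathfrak r)|\tilde N|_2+|f_4|_2 .
\end{aligned}
$$

Now set
$$z_i^\sharp=z_i-\sum_{\lambda_k\ne\lambda_i}\frac{\beta_{ik}\,l_kw_X}{\lambda_i-\lambda_k}.$$
Up to lower-order terms, $(\partial_t+\lambda_i\partial_X)(l_kw_X)=(\lambda_i-\lambda_k)z_k$. Hence $z^\sharp$ satisfies the same system with all couplings between different speeds removed, and with remainders that obey the same bounds.

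By Steps 1 and 2 and by (2.4), the integrals $\iint\mathcal O_i^2$ for $i\le3$ and $\iint|\mathcal O_4z_4^\sharp|$ are controlled. Also $z^\sharp-z=O(|y_X|+\varpi|S_X|)$, and all the norms of this difference that we need are controlled.

*Step 4: the boundary condition.* Consider the subshock of the 1-shock; the other is symmetric. The jump conditions give $W(0+)$ as a smooth function of $W(0-)$ and $\delta'$.

With the upstream state fixed, an increase of the mass flux raises $p$ and lowers $u$ behind the subshock. So $l_1\,\partial W(0+)/\partial\delta'\ne0$, which is the stability condition needed for the local theory.

Thus $w(0+)$ and $\delta'$ are smooth functions of $w(0-)$ and $l_1(\bar W)w(0+)$, vanishing at the origin. Differentiate twice along the front, which is noncharacteristic, and use (2.3). This yields
$$|z(0+)|\lesssim|z_1(0+)|+|w|_1(0+)+|w|_2(0-)+|\delta'|. \tag{5.2}$$

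*Step 5: weights.* In an upstream region, all characteristics exit through $x_j=0-$. The unweighted estimate for $z^\sharp$ then suffices.

In the main region, let $\sigma_{ij}$ be the sign of $(\partial_t+\lambda_i\partial_X)x_j$ on the side of shock $j$. It is negative for the acoustic family of that shock, and positive for the other three. Choose $0\le\varphi_0\in C_c^\infty$ equal to $1$ on $[-1,1]$, and set
$$a_i=\exp\Big(-M\sum_j\sigma_{ij}\int_0^{x_j}\varpi\,dx-M\operatorname{sgn}(\lambda_i)\int_{-\infty}^X\varphi_0\Big).$$
Note that $a_3=a_4$.

For large $M$, the derivatives of these weights absorb all $O(\varpi)$ coefficients and the coefficients on the strip. Outside its own side, the factor belonging to shock $j$ has an exponentially small derivative, whose contribution is $O(\mathcal R)$.

At each subshock, multiply the weight of the incoming family by $1+M_1\chi_0(x_j/L_0)$, where $\chi_0$ is a cutoff equal to $1$ near $0$. By (5.2), for large $M_1$ the boundary terms have the good sign, up to controlled quantities. For large $L_0$, the derivative of this factor is absorbed by the damping $-b/(2aK)$.

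Integrating $\sum_ia_i|z_i^\sharp|^2$ now shows that
$$\sup\|y_{XX}\|_{L^2}^2+\iint|y_{XX}|^2+\int\mathcal T\,dt$$
is controlled. Lemma 5.1 with $k=2$ completes the proof. ∎

## Section 6. Stability

**6.1. Matching the two energies.**

**Proposition 6.1.** *For every $L$, the integral $\int\mathcal L_L\,dt$ is negligible.*

**Proof.** Let $\chi_0$ be smooth, even, nonincreasing in $|x|$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For each shock, put $\chi=\chi_0(\varepsilon x_j)$. Take $d$ so large that $\chi$ is supported on the side of that shock. We write $o(1)$ for a constant that tends to zero with $\varepsilon$.

*The layers.* Multiply (3.7) by $\chi$ and integrate. By (2.5), the error terms are $O(C_\varepsilon\mathcal R)$.

At a subshock, we have
$$\iint\frac{\Phi^2}\varpi\,Y(t-x)^2\le\int_0^\infty\frac{\Phi^2}\varpi\,dx\ \Big(\int_0^{t_0}Y^2dt+C\|w_0\|_{H^2}^2\Big).$$
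By Lemma 3.2, (4.2) and (4.3), the boundary flux absorbs this term with a strict margin. The boundary errors are negligible by Proposition 5.3.

Define
$$\mathcal I_j=\iint\chi\big[\varpi(Z^2+U^2+\zeta^2)+n^2\big]+\int V(0+)^2dt,$$
where the last term is present only at a subshock. Propositions 4.2 and 4.3 give
$$\epsilon_*\mathcal I_j-\iint\chi'\mathcal F\le C_\varepsilon\mathcal R+o(1)\mathcal N^2. \tag{6.1}$$

*The far field.* Multiply the inequality of Lemma 5.2 by a weight $\Gamma$, defined as follows.

- Upstream of a subshock, $\Gamma=0$.
- Upstream of a fully dispersed shock, $\Gamma=C_-(1-\chi)$, with $C_-$ large.
- Elsewhere, $\Gamma=1-\sum_j\chi$.

Upstream of a fully dispersed shock, also add the identity for $\Gamma S^2$ that follows from (2.3).

The weight $\Gamma$ vanishes for $|x_j|\le1/\varepsilon$. So there are no boundary terms, and by (2.5) the terms containing $\varpi$ contribute $o(1)\mathcal N^2$.

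Add the inequalities (6.1), each multiplied by the constant that undoes its normalization. With $\psi=(1-\delta')\mathcal A+\tilde p\tilde u$, the terms that contain $\chi'$ are, in normalized units,
$$\iint_{x>0}|\chi'|(\mathcal F-\psi)+\iint_{x<0}|\chi'|\big(C_-(\psi+S^2)-\mathcal F\big). \tag{6.2}$$
They appear on the left side. The second integral occurs only for a fully dispersed shock.

*The matching.* At an endstate, $A+B=A_e:=cv/((c+1)p)$. We have $A_e<1$ downstream and $A_e>1$ upstream. On the support of $\chi'$, the definitions give
$$Z=\tilde u+A_e\tilde p,\qquad \Xi=U=-(\tilde u+\tilde p),$$
up to errors $O\big(|\tilde N|+|n|+|\omega|+(\varpi+\mathcal N)|w|\big)$. Upstream, $\zeta=-S/(c+1)$ with the same errors. Moreover,
$$2\psi=\tilde u^2+2\tilde u\tilde p+A_e\tilde p^2+O\big(|\tilde N||y|+(\varpi+\mathcal N)|w|^2\big).$$

Downstream, we discard the nonnegative terms of $\mathcal F$ that contain $G$ and $\ell$. The principal part of $2(\mathcal F-\psi)$ is then
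$$(2+A_e)\tilde u^2+6A_e\tilde u\tilde p+A_e(2+A_e)\tilde p^2 .$$
Its determinant is $A_e(1-A_e)(4-A_e)>0$, so it is positive definite.

Upstream, the principal part of $\psi+S^2$ is positive definite in $(\tilde u,\tilde p,S)$. So it dominates that of $\mathcal F$ when $C_-$ is large.

Both integrands in (6.2) are therefore bounded below by
$$-C|\chi'|\big(\tilde N^2+n^2+\omega^2+(\varpi+\mathcal N)|w|^2\big).$$
Now $r$, viewed as a linear form in $\dot W$, vanishes on the entropy direction $\dot P=\dot N=0$. Hence
$$|n|\lesssim|y_X|+|\tilde N|+\varpi|w|+\mathcal N|w|_1+|\omega_t| .$$
Recall that $|\chi'|\lesssim\varepsilon$, that $\bar\omega$ decays exponentially, and that $\int(Y^2+Y'^2)\,dt\lesssim\mathcal N^2+\mathcal R$. Using (2.5), we conclude that (6.2) is at least $-o(1)\mathcal N^2-C_\varepsilon\mathcal R$. Thus
$$\sum_j\mathcal I_j\le o(1)\mathcal N^2+C_\varepsilon\mathcal R. \tag{6.3}$$

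*Recovery of $w$.* Take $1/\varepsilon>L\ge1$. By (6.3) and Lemma 3.2, the space-time $L^2$ norms of $V,U,E,\omega,n$ on $|x|\le L$ obey (6.3), with constants depending on $L$. As always, $x>0$ if there is a subshock.

Since $A\ne1$, the four fluxes in (3.1) are local coordinates. So $w$ is a smooth function of $(V,U,E,\tilde\theta)$. Put
$$\theta^\sharp=\tilde\theta+\frac{\bar\theta}{h}e-\frac{K\bar p}b\,\omega .$$
We have $\dot\theta=\mu n+K\bar p\,\omega_t/b+\bar\theta\sigma/h$. Combine this with (3.3), with $\omega_t=-\omega_x-\kappa_1\omega$, and with the last equation of (3.1). We obtain
$$\theta^\sharp_x=k(x)\theta^\sharp+O\big(|V|+|U|+|E|+|\omega|+|n|+\mathcal N|w|_2\big),$$
where $k$ is a bounded function.

The homogeneous solution of this scalar equation is positive. For a fully dispersed shock, its coefficient is therefore fixed by (2.2). At a subshock, it is fixed by $\theta^\sharp(0+)=\tilde\theta(0-)+O(|Y|)$.

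This bounds $\iint_{|x|\le L}|w|^2$ in the layer. The bound for $\int|\delta'|^2dt$ follows from Section 2.1 or from Lemma 3.2. Upstream of a subshock, $\iint_{-L\le x<0}|w|^2$ is negligible by Proposition 5.3 and Lemma 5.1. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

**6.2. Proof of Theorem 1.3.** By Proposition 5.3, there is a fixed $L$ such that
$$\mathcal N^2\lesssim\mathcal R+\int\mathcal L_L\,dt .$$
Proposition 6.1 then gives $\mathcal N^2\lesssim\mathcal R$. Hence, as long as $\mathcal N$ is small,
$$\mathcal N\le C\big(\|w_0\|_{H^2}+d^{-1/4}\big).$$
The norm $\mathcal N$ depends continuously on $t_0$, and it is $O(\|w_0\|_{H^2})$ at $t_0=0$. It bounds the Lipschitz norm of the perturbation. Continuation therefore gives a global solution, satisfying this bound with $t_0=\infty$.

The function $\|y_X(t)\|_{L^2}^2$ is integrable in time. It is also Lipschitz, by (2.3) and the $H^2$ bound. So it tends to zero. The length of each region is infinite or tends to infinity, and hence $\|y\|_{L^\infty}\to0$.

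By the proof of Lemma 5.1, the source in the equation for $S$ is integrable in time for almost every $X$. Thus $S(X,t)$ has a limit $S_\infty(X)$. The convergence holds in $L^2$, since $|S|\le\Sigma_0$.

The subshocks leave every bounded set, so $S_\infty\in H^2(\mathbb R)$. By interpolation, the convergence is uniform. Finally, $S_\infty$ vanishes at infinity. So $w\to0$ near each shock, and $\delta_j'\to0$. ∎

**Proof of Theorem 1.2.** Apply Theorem 1.3 to the Riemann solution that consists of the shock alone, after translating the data so that the shock starts at distance $d^2$ from the origin.

The background (1.5) differs from the exact profile in $H^2$ by a quantity that tends to zero as $d\to\infty$, uniformly in $t$. This difference also tends to zero as $t\to\infty$. Up to translation, the solution and its shift do not depend on $d$. Let $d\to\infty$. ∎

**Proof of Corollary 1.4.** Use (1.4), together with $\delta_j(t)=o(t)$ and the decay of $S_\infty$ at infinity. The rescaled function $\lambda^e(X/\tau,t/\tau)$ converges to the centered fan, and the rescaled profiles converge to the shocks. ∎

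## Appendix A1. Bounds on the Background

The smooth rarefaction is that of Matsumura and Nishihara [MN]. Along the characteristic starting at $X_0$, let $F=\partial_X\lambda^e(X_0,0)$. Then
$$\lambda^e_X=\frac F{1+tF},\qquad \partial_X=\frac1{1+tF}\,\partial_{X_0}.$$
We have $0<F\lesssim1/d$, and $|\partial_{X_0}^kF|\lesssim F/d$ for $k\ge1$. Therefore
$$\lambda^e_X\lesssim\frac1{d+t},\qquad |\partial_X^k\lambda^e|\lesssim\frac{F}{d\,(1+tF)^3}\quad(k\ge2).$$
Since $F$ decays exponentially on the scale $d$, integration in $X_0$ gives $\|\partial_X^k\lambda^e\|_{L^1}\lesssim(d+t)^{-1}$ for $k\ge2$.

Both $\bar u_X$ and $-\bar P_t$ are comparable to $\lambda^e_X$. Since $\bar P$ is bounded, this gives $\int\mathfrak r\,dt\lesssim1$.

The choice $N=P_t/(c+1)$ cancels the first-order terms in (2.1). In the equation for $R$ this is immediate. In the equation for $P$, it follows from $u_X/v=-cP_t/(c+1)$ at equilibrium and from
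$$a(c+1)-Kc+b=0 .$$
The residual is thus $O\big((\lambda^e_X)^2+|\lambda^e_{XX}|\big)$, and its last component is $O\big((\lambda^e_X)^2\big)$. Its derivatives satisfy the corresponding bounds.

Finally, both acoustic waves start at distance $d^2$ from the origin and move away from it. On the strip, they differ from $W_l$ and $W_r$, together with their derivatives, by
$$O\big(e^{-\epsilon_*(d+t/d)}\big)=O\big((d+t)^{-2}\big).$$
These estimates give (2.4).
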